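\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\GK}{\mathcal{GK}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
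\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title[Griffiths positivity in positive characteristic]{Griffiths positivity in positive characteristic \\ Heights of $F$-crystals and ampleness of the Griffiths line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue in characteristic $p$ of Griffiths' positivity theorem, for every prime and every weight, with no lifting hypothesis. For a smooth or semistable family over a proper base, whose fibers have torsion-free crystalline cohomology and degenerate Hodge--de Rham spectral sequences, the Griffiths line bundle is nef. Its degree on a curve bounds the instability of the de Rham cohomology, with the optimal constant $p/(p-1)$, and vanishes exactly when the crystalline cohomology does not vary along the curve. In the absence of such curves it is ample.

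Nefness was known for primes larger than the weight, by an argument using only the $F$-zip of the family. We show that it fails for $F$-zips of weight $p$. Our proof uses the whole $F$-crystal, over finite coverings of the base, together with the determinant of Bhatt and Scholze.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Griffiths line bundle of a family of varieties in characteristic $p$}

To a polarized variation of Hodge structures $(\cH,\Fil^\bullet)$, Griffiths attached the line bundle $\bigotimes_{a\geq1}\det\Fil^a$. He proved that it is semipositive, that it has degree zero on a complete curve only when the Hodge filtration is flat there, and that it is ample on a compact base with finite period map \cite{Griffiths70}. Peters extended the statement about curves to degenerating variations \cite{Peters84}. The degree in question, called the Griffiths height in \cite{Mordant24}, is the geometric counterpart of Kato's height of motives \cite{Kato18}.

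These theorems rest on a curvature computation. In characteristic $p$ there is no curvature, and the Hodge bundles themselves need not be nef \cite{MB81}. Whether the Griffiths line bundle remains positive was known only in special cases, recalled in \ref{discussion}. The purpose of this paper is to show that it does.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Let $S$ be a reduced $k$-scheme of finite type, with a fine Zariski log structure, and let
$$f:X\lra S$$
be a proper log smooth morphism of Cartier type \cite{Kato89}. The main examples are smooth proper morphisms, with trivial log structures, and semistable pencils over a smooth curve. Differential forms and crystalline cohomology are understood in the logarithmic sense.

We call $f$ a \emph{Mazur--Ogus family} if the numbers $h^{a,b}:=\dim H^b(X_s,\Omega^a_{X_s})$ do not depend on $s\in S(k)$, and if, for every $s$ and every $j$:
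\begin{equation}\label{MO}
\rk H^j_{\cris}(X_s)=b_j:=\sum_{a+b=j}h^{a,b}.
\end{equation}
Condition \eqref{MO} says that the crystalline cohomology of $X_s$ is torsion-free and that its Hodge--de Rham spectral sequence degenerates. The sheaves $R^bf_*\Omega^a_{X/S}$ and $\cH^n:=R^nf_*\Omega^\bullet_{X/S}$ are then locally free and commute with base change. The Griffiths line bundle in degree $n$ is:
$$\GK^n(f):=\bigotimes_{a\geq1}\big(\det R^{n-a}f_*\Omega^a_{X/S}\big)^{\otimes a}.$$

\begin{theorem}\label{thm geom}
Let $f:X\to S$ be a Mazur--Ogus family with $S$ proper over $k$, and let $n\geq0$. Denote by $\gamma:C\to S$ any morphism from a connected smooth projective curve.
\begin{enumerate}[(1)]
\item The line bundle $\GK^n(f)$ is nef. More precisely, every subbundle $G$ of $\gamma^*\cH^n$ satisfies:
\begin{equation}\label{slope geom}
\deg G\leq\frac{p}{p-1}\,\deg\gamma^*\GK^n(f).
\end{equation}
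\item The degree of $\gamma^*\GK^n(f)$ is zero if and only if the $F$-crystals $H^n_{\cris}(X_{\gamma(x)})$, $x\in C(k)$, are pairwise isomorphic.
\item The line bundle $\GK^n(f)$ is ample if and only if the condition in (2) fails for every non-constant $\gamma$.
\item Assume that the log structures are trivial, that $f$ is projective, and that for every $s\in S(k)$ the map given by cup product with the Kodaira--Spencer class:
$$T_sS\lra\bigoplus_{a+b=n}\Hom\big(H^b(X_s,\Omega^a),H^{b+1}(X_s,\Omega^{a-1})\big)$$
is injective. Then $\GK^n(f)$ is ample.
\end{enumerate}
\end{theorem}

The constant in \eqref{slope geom} cannot be improved. Moret-Bailly's pencil of abelian surfaces \cite{MB81} has Hodge bundle $\cO(p)\oplus\cO(-1)$ on $\PP^1$, and $G=\cO(p)$ gives equality.

For a smooth family of surfaces, Serre duality shows that $\det R^1f_*\Omega^1_{X/S}$ is torsion. Theorem \ref{thm geom} with $n=2$ is therefore a statement about $\det f_*\omega_{X/S}$. Another consequence is a boundedness property of Northcott type, in which neither the dimension of the fibers nor the number of singular ones plays any role.

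\begin{corollary}\label{cor bounded}
Fix a connected smooth projective curve $C$ and integers $n$, $r$, $B$. When $f$ runs over the Mazur--Ogus families over $C$ with $b_n=r$ and $\deg\GK^n(f)\leq B$, the filtered vector bundles $(\cH^n,\Fil^\bullet)$ form a bounded family.
\end{corollary}

\subsection{Main Theorem}

We shall deduce Theorem \ref{thm geom} from a statement about $F$-crystals over perfect schemes, which involves neither a connection nor any condition on Hodge numbers.

\subsubsection{Notation}\label{notation}
Let $T$ be a quasi-compact separated perfect $k$-scheme, and let $\sigma$ denote the Frobenius of $T$ and of $W(\cO_T)$. A \emph{Witt bundle} on $T$ is a locally free $W(\cO_T)$-module $M$ of finite rank; we write $\Mb:=M/pM$. An \emph{isogeny} $u:M'\to M$ is an injective map of Witt bundles whose cokernel is killed by a power of $p$. Bhatt and Scholze attach to this cokernel a determinant (see Section \ref{recall}):
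$$\delta(u)\in\Pic(T).$$
Picard groups will be written additively.

An \emph{$F$-crystal} over $T$ is a Witt bundle $M$ with an isogeny $\phi:\sigma^*M\to M$. It is \emph{constant} if it is pulled back from $\Spec k$. Its \emph{Griffiths class} is:
$$\GK(M):=\delta(\phi).$$

We denote by $S^{\pf}$ the perfection of a $k$-scheme $S$ of finite type, so that $\Pic(S^{\pf})=\Pic(S)[1/p]$. For a variety $Y$, we denote by $Y^+$ its normalization in an algebraic closure $\Kb$ of its function field. This is a perfect scheme, the limit of the normal finite coverings $Y'$ of $Y$.

If $C$ is a connected smooth projective curve, a vector bundle on $C^+$ comes from a bundle $G'$ on a finite covering $C'$, and we define its degree as $\deg G'/[C':C]$. The \emph{height} of an $F$-crystal $M$ over $C^+$ is the rational number:
$$\hgt(M):=\deg\GK(M).$$

\subsubsection{}
With this notation, our main result reads as follows.

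\begin{theorem}\label{thm main}
Let $C$ be a connected smooth projective curve, and $M$ an $F$-crystal over $C^+$.
\begin{enumerate}[(1)]
\item Every isogeny of Witt bundles $u:M'\to M$ satisfies:
\begin{equation}\label{main ineq}
\hgt(M)+(p-1)\deg\delta(u)\geq0.
\end{equation}
In particular $\hgt(M)\geq0$. Moreover $\deg\Mb=0$, every quotient bundle of $\Mb$ has degree at least $-\hgt(M)/(p-1)$, and every subbundle has degree at most $\hgt(M)/(p-1)$.
\item The following are equivalent: \emph{(a)} $\hgt(M)=0$; \emph{(b)} $M$ is constant; \emph{(c)} the fibers of $M$ at the closed points of $C^+$ are pairwise isomorphic.
\end{enumerate}
Let $S$ be a proper $k$-scheme, and $M$ an $F$-crystal over $S^{\pf}$.
\begin{enumerate}[(1),start=3]
\item If $\GK(M)$ has positive degree on every curve in $S$, then it is ample.
\end{enumerate}
\end{theorem}

\subsubsection{}
Section \ref{deduction} derives Theorem \ref{thm geom} and Corollary \ref{cor bounded} from Theorem \ref{thm main}. After the reminders of Section \ref{recall}, part (1) of Theorem \ref{thm main} is proved in Section \ref{degrees}. Parts (2) and (3) are proved in Section \ref{completion}, using a construction carried out in Section \ref{lowest}. The one step that requires the theory of weights, Proposition \ref{prop Higgs}, is postponed to Section \ref{proof Higgs}.

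\subsection{Discussion}\label{discussion}

In weight one, for abelian schemes, positivity and ampleness are theorems of Moret-Bailly \cite{MB85}, proved with theta functions; see \cite{Yuan21,GLP25} for later work on their Hodge bundles. The Kuga--Satake construction transfers these results to K3 surfaces \cite{Maulik14,Madapusi15}. For families that lift modulo $p^2$, with $p$ large enough, non-negativity also follows from the semistability of the associated Higgs bundle \cite{OV07,Langer15}.

The closest earlier result is due to Goldring, and relies on his joint work with Brunebarbe, Koskivirta and Stroh. Following a suggestion of Moonen and Wedhorn \cite{MW04}, he regards the $F$-zip $\cH^n$ as a period map modulo $p$. He proves that its Griffiths line bundle is nef on a projective base, provided the Hodge cocharacter is orbitally $p$-close \cite[Corollary 3.3.15]{Goldring19}. For $GL_r$, this means that the largest difference between two Hodge degrees is at most $p-1$ times the smallest non-zero one, which holds when $n<p$.

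Theorem \ref{thm geom} removes this restriction. That cannot be done at the level of $F$-zips: in \ref{zip} we exhibit an $F$-zip on $\PP^1$, with Hodge degrees in $[0,p]$, whose Griffiths line bundle has negative degree. To our knowledge, the bound \eqref{slope geom} and parts (2) to (4) are new in this generality even when $n<p$.

The proof of \eqref{main ineq} compares two rates of growth. The determinant of the $m$-th iterate of $\phi$ grows like $p^m$, while the length of its cokernel grows like $m$. Applied to the elementary modifications of Langton \cite{Langton75}, this gives the bound on subbundles, which takes the place of the curvature estimates. Ampleness is then obtained by induction along the zeros of sections that behave like the Hasse invariants of \cite{GK19}. These sections exist only on finite coverings of the base, and they are built with the slope estimates that underlie \cite{Katz79}.

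We do not treat non-proper bases, and we do not prove that $\GK^n(f)$ is semiample when it fails to be ample. The analogues of these two statements over $\mathbb{C}$ (see \cite{BBT23}) remain open in characteristic $p$, as far as we know.

\section{Proof of Theorem \ref{thm geom} from Theorem \ref{thm main}}\label{deduction}

\subsection{The $F$-crystal of a Mazur--Ogus family}

The next proposition is a relative form of Mazur's theorem. Its proof follows the method of Berthelot and Ogus \cite[\S8]{BO78}.

\begin{proposition}\label{prop comparison}
Let $f:X\to S$ be a Mazur--Ogus family. There is an $F$-crystal $M$ over $S^{\pf}$ such that $\sigma^*M$ is the $n$-th relative crystalline cohomology of $f$, and such that on $S^{\pf}$:
$$\sigma^*\Mb\simeq\cH^n\quad\mbox{and}\quad\GK(M)=\GK^n(f).$$
In particular $\sigma^*M_s\simeq H^n_{\cris}(X_s)$ for every $s\in S(k)$.
\end{proposition}

\begin{proof}
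Let $U$ be an affine open subset of $S$ on which the log structure has a chart, and write $U^{\pf}=\Spec R$. Teichm\"uller representatives lift the log structure to $W(R)$, functorially in $U$. Let $\mathcal{K}$ be the log prismatic complex of $X_R$ over the prism $(W(R),(p))$. By \cite[Theorem 2]{KY23}, it has the following properties:
\begin{itemize}
\item its cohomology commutes with completed base change, and $\sigma^*R\Gamma(\mathcal{K})$ is the crystalline cohomology of $X_R$, whose reduction modulo $p$ is the de Rham cohomology;
\item the cohomology sheaves of $\mathcal{K}/p$, with the Bockstein differential, form the de Rham complex $\Omega^\bullet$ of $X_R$ over $R$;
\item the Frobenius factors as $\sigma^*\mathcal{K}\simeq L\eta_p\mathcal{K}\to\mathcal{K}$.
\end{itemize}

Represent $\mathcal{K}$ by a complex of $p$-torsion-free sheaves in non-negative degrees, and put $Z^j:=\{x\in\mathcal{K}^j\mid dx\in p\mathcal{K}^{j+1}\}$. For $i\geq0$, define a subcomplex $\mathcal{K}_i$ by:
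$$\mathcal{K}_i^j:=\mathcal{K}^j\ \mbox{ if }j<i,\qquad\mathcal{K}_i^j:=p^{j-i}Z^j\ \mbox{ if }j\geq i.$$
These subcomplexes increase from $\mathcal{K}_0=\eta_p\mathcal{K}$ and exhaust $\mathcal{K}$. They satisfy:
\begin{equation}\label{Nygaard}
\mathcal{K}_i/p\mathcal{K}_{i+1}=\tau_{\leq i}(\mathcal{K}/p)\quad\mbox{and}\quad\mathcal{K}_i/\mathcal{K}_{i-1}\simeq\Omega^{\geq i}.
\end{equation}
The first equality is immediate. The second map sends $p^{j-i}x$ to the class of $x$ in $H^j(\mathcal{K}/p)$, and is surjective. Its kernel is $\mathcal{K}^{i-1}/Z^{i-1}$ in degree $i-1$, and an extension of $\mathcal{K}^j/Z^j$ by $\mathcal{K}^{j-1}/Z^{j-1}$ in degree $j\geq i$. The differential identifies each quotient term with the next subobject, so this kernel is acyclic. In particular $\mathcal{K}_i\simeq\mathcal{K}$ for $i$ large.

By \eqref{Nygaard}, the complex $\mathcal{K}_i/p$ is an iterated extension of the $\Omega^a[-a]$, each occurring once. Thus $R\Gamma(\mathcal{K}_i)$, which is derived $p$-complete, is a perfect complex over $W(R)$. Near any closed point it is represented by a complex of free modules whose $j$-th term has rank at most $b_j$. After specializing to any nearby closed point and inverting $p$, its $j$-th cohomology has dimension $b_j$, by \eqref{MO}. The differentials therefore vanish at all these points, and so they vanish, $R$ being reduced.

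Hence every $H^j(\mathcal{K}_i)$ is a Witt bundle of rank $b_j$. The maps $H^j(\mathcal{K}_{i-1})\to H^j(\mathcal{K}_i)$ are then injective, and \eqref{Nygaard} yields exact sequences:
$$0\lra H^n(\mathcal{K}_{i-1})\lra H^n(\mathcal{K}_i)\lra H^n(\Omega^{\geq i})\lra0.$$
The last term is $\Fil^i\cH^n$, because the Hodge--de Rham spectral sequence degenerates at all closed points and its initial terms are locally free.

Put $M:=H^n(\mathcal{K})$. All these constructions are functorial, so they glue over $S^{\pf}$. The Frobenius of $M$ is the composite of the injections above, starting from $H^n(\mathcal{K}_0)=\sigma^*M$. Its determinant is therefore $\sum_{i\geq1}\det\Fil^i\cH^n=\GK^n(f)$.
\end{proof}

\subsection{Heights and the Kodaira--Spencer class}

For part (4) we shall need the following statement, proved in Section \ref{proof Higgs}.

\begin{proposition}\label{prop Higgs}
Let $f:X\to C$ be a smooth projective Mazur--Ogus family over a connected smooth projective curve, with trivial log structures. If $\deg\GK^n(f)=0$, then cup product with the Kodaira--Spencer class is zero on $\bigoplus_{a+b=n}R^bf_*\Omega^a_{X/C}$.
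\end{proposition}

\subsection{End of the proof}

Let $M$ be as in Proposition \ref{prop comparison}. A morphism $\gamma:C\to S$ induces a morphism $C^+\to S^{\pf}$, and the pullback of $M$ has height $\deg\gamma^*\GK^n(f)$.

Since $\sigma$ is an automorphism of $C^+$, a subbundle $G$ of $\gamma^*\cH^n$ becomes on $C^+$ the pullback by $\sigma$ of a subbundle of $\Mb$, of degree $\deg G/p$. Parts (1), (2) and (3) of Theorem \ref{thm geom} now follow from the corresponding parts of Theorem \ref{thm main}.

In the situation of (4), let $C$ be the normalization of a curve in $S$. The map $C\to S$ is generically an immersion, so the cup product in Proposition \ref{prop Higgs} is non-zero. Hence $\GK^n(f)$ has positive degree on $C$, and (3) applies.

For Corollary \ref{cor bounded}, put $B':=pB/(p-1)$. The bundles $\cH^n$ have rank $r$ and degree zero, and their subbundles have degree at most $B'$, so they form a bounded family. The degrees of $\Fil^1,\dots,\Fil^n$ are at most $B'$ and have a non-negative sum. They are therefore bounded, and the filtrations lie in finitely many Quot schemes. \qed

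\section{Some results on perfect schemes}\label{recall}

\subsection{The determinant of an isogeny}

We use the two following theorems of Bhatt and Scholze.

\begin{theorem}[{\cite[\S5]{BS17}}]\label{BS det}
The determinant of vector bundles on $T$ extends to a homomorphism, compatible with pullback, from the Grothendieck group of perfect complexes of $W(\cO_T)$-modules supported on $p=0$ to $\Pic(T)$.
\end{theorem}

By definition, $\delta(u)$ is the image of the cokernel of $u$. Consequently:
\begin{equation}\label{additivity}
\delta(u\circ v)=\delta(u)+\delta(v)\quad\mbox{and}\quad\delta(\sigma^*u)=p\,\delta(u),
\end{equation}
and $\GK$ is additive in short exact sequences of $F$-crystals.

If $R$ is a perfect domain, then $p$ is a prime element of $W(R)$. Hence, when $T$ is integral, a map $u$ between Witt bundles of the same rank is an isogeny if and only if $\det u$ is $p^l$ times an isomorphism, for some $l$. We call $l$ the \emph{length} of $u$, and denote it by $l(u)$.

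\begin{theorem}[{\cite[Theorem 8.3]{BS17}}]\label{BS ample}
Let $N$ be a finite free $W(k)$-module and $l\geq0$. The isogenies $u:M\to N\otimes W(\cO_T)$ of length $l$ are parametrized by the perfection $\mathrm{Gr}$ of a projective $k$-scheme. The determinant $\Theta$ of the universal isogeny is ample.
\end{theorem}

\subsection{The schemes $Y^+$}\label{plus}

Vector bundles on $Y^+$, maps between them, and morphisms from $Y^+$ to $k$-schemes of finite type all descend to some finite covering $Y'$. A morphism from a smooth curve $C$ to $Y'$ lifts to a morphism $C^+\to Y^+$.

For a Witt bundle $M$ on $Y^+$, we denote by $M_\eta$ its pullback to $\Spec\Kb$. If $\Spec R$ is open in $Y^+$, the expansion in Teichm\"uller representatives shows that:
\begin{equation}\label{saturated}
W(R)[1/p]\cap W(\Kb)=W(R).
\end{equation}
So a map of Witt bundles is divisible by $p^c$ as soon as its generic fiber is.

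\begin{lemma}\label{lem H1}
For a connected smooth projective curve $C$, we have $H^0(C^+,W(\cO))=W(k)$ and $H^1(C^+,W(\cO))=0$.
\end{lemma}

\begin{proof}
Let $C'$ be a finite covering, with Jacobian $J$. Multiplication by $p$ on $J$ acts by zero on $H^1(J,\cO)=H^1(C',\cO)$. Pulling it back to $C'$ and normalizing a component gives a covering that kills $H^1(C',\cO)$. Hence $R\Gamma(C^+,\cO)=k$. By induction $R\Gamma(C^+,W_m(\cO))=W_m(k)$ for all $m$, and we pass to the limit.
\end{proof}

\section{Degrees of isogenies over a curve}\label{degrees}

In this section $C$ is a connected smooth projective curve.

\subsection{A lower bound linear in the length}

\begin{lemma}\label{lem linear}
For every Witt bundle $M$ on $C^+$ there is a constant $a$ such that every isogeny $u:M'\to M$ satisfies:
$$\deg\delta(u)\geq-a\,l(u).$$
\end{lemma}

\begin{proof}
Choose a line bundle $A$ such that $\Mb\otimes A$ is globally generated, and put $a:=\deg A$. If a vector bundle $G$ receives a generically surjective map from $\Mb$, then $\det(G\otimes A)$ has a non-zero section. So $\deg G\geq-a\rk G$.

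Regard $M'$ as a subsheaf of $M$. We construct Witt bundles $M=M_0\supset M_1\supset\cdots$, all containing $M'$, such that:
\begin{equation}\label{induction}
p^iM\subset M_i\quad\mbox{and}\quad M_{i,\eta}=M'_\eta+p^iM_\eta.
\end{equation}
Given $M_i$, let $G_i$ be the quotient of $\Mb_i$ by the saturation of the image of $\Mb{}'$. It is a vector bundle, as one sees by descending to a smooth finite covering of $C$. Let $M_{i+1}$ be the kernel of $M_i\to G_i$. Locally it has the form $P\oplus pQ$ for some decomposition $M_i=P\oplus Q$, so it is a Witt bundle. It contains $M'$ and $pM_i$, and is generically their sum. This proves \eqref{induction} for $i+1$.

For $i$ large, $M'\to M_i$ is an isogeny of length zero, hence an isomorphism. Therefore:
$$\delta(u)=\sum_i\det G_i\quad\mbox{and}\quad l(u)=\sum_i\rk G_i.$$
By \eqref{induction}, multiplication by $p^i$ induces a generically surjective map $\Mb\to G_i$. The lemma follows.
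\end{proof}

\subsection{Proof of Theorem \ref{thm main} (1)}

Let $\phi_m:\sigma^{m*}M\to M$ be the $m$-th iterate of $\phi$. Apply Lemma \ref{lem linear} to the isogeny $\phi_m\circ\sigma^{m*}u$. Using \eqref{additivity}, we obtain:
$$\frac{p^m-1}{p-1}\,\hgt(M)+p^m\deg\delta(u)\geq-a\,\big(m\,l(\phi)+l(u)\big).$$
Dividing by $p^m$ and letting $m$ tend to infinity gives \eqref{main ineq}.

The case $u=\mathrm{id}$ shows that $\hgt(M)\geq0$. If $G$ is a quotient bundle of $\Mb$, the kernel of $M\to G$ is a Witt bundle, and its inclusion in $M$ has determinant $\det G$. Hence $\deg G\geq-\hgt(M)/(p-1)$. Finally $p^{-l(\phi)}\det\phi$ identifies $\sigma^*\det\Mb$ with $\det\Mb$. So $\deg\Mb=0$, and the bound for subbundles follows from the bound for quotients. \qed

\subsection{An $F$-zip of negative degree}\label{zip}

An $F$-zip is a vector bundle $V$ with a descending filtration $\Fil^\bullet$, an ascending filtration $D_\bullet$, and isomorphisms $\sigma^*\gr^a_{\Fil}\simeq\gr_a^D$ \cite{MW04}. On $\PP^1$, with indices modulo $3$, put:
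$$\omega_1:=\cO(-1),\qquad\omega_2:=\cO(-p),\qquad\omega_3:=\cO(p^2),$$
$$V_1:=\cO^{\oplus2},\qquad V_2:=\cO(-p)\oplus\cO(p),\qquad V_3:=\cO(p^2)\oplus\cO(-p^2).$$
Each $V_j$ has trivial determinant, and contains both $\omega_j$ and $\omega_{j-1}^{-p}$ as subbundles. This gives two exact sequences:
$$0\to\omega_j\to V_j\to\omega_j^{-1}\to0\quad\mbox{and}\quad0\to\omega_{j-1}^{-p}\to V_j\to\omega_{j-1}^{p}\to0.$$

Let $(a_1,a_2,a_3):=(p,p,1)$. Define $\Fil^\bullet$ on $V:=V_1\oplus V_2\oplus V_3$ by the first sequences, placing $\omega_j^{-1}$ in degree $0$ and $\omega_j$ in degree $a_j$. Define $D_\bullet$ by the second ones, placing $\omega_j^{-p}$ in degree $0$ and $\omega_j^p$ in degree $a_j$. We obtain an $F$-zip with Hodge degrees $0$, $1$ and $p$, whose Griffiths line bundle has degree:
$$\sum_ja_j\deg\omega_j=-p-p^2+p^2=-p.$$
So Goldring's range $[0,p-1]$ of Hodge degrees is optimal for $F$-zips. By Theorem \ref{thm geom}, this $F$-zip does not come from a Mazur--Ogus family.

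\section{Construction of the quotient of lowest slope}\label{lowest}

In this section $Y$ is a proper variety, and $M$ is a non-zero $F$-crystal over $Y^+$. Slopes are Newton slopes.

\subsection{Extension of linear forms}

\begin{lemma}\label{lem extension}
Let $t\geq1$ and $b\geq0$ be integers such that all slopes of $M_\eta$ are at least $b/t$. Every linear form $\ell:M_\eta\to W(\Kb)$ satisfying $\ell\circ\phi_t=p^b\,\sigma^{t*}\ell$ extends to a linear form $M\to W(\cO_{Y^+})$.
\end{lemma}

\begin{proof}
Work on an affine open subset $\Spec R$, lying over an affine open subset of a finite covering of $Y$, on which $M$ is free. Regard $\ell$ as a row vector, and let $\Phi_m$ be the matrix of $\phi_{mt}$.

By the Dieudonn\'e--Manin classification, there is an integer $c\geq0$ such that, for all $m$, the matrix $\Psi_m:=p^{c-mb}\Phi_m$ has entries in $W(\Kb)$. By \eqref{saturated} its entries lie in $W(R)$. Iterating the hypothesis on $\ell$ gives:
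\begin{equation}\label{iterate}
p^c\,\sigma^{mt}(\ell)=\ell\,\Psi_m.
\end{equation}

Write $\ell=\sum_ip^i[\ell_i]$, where the $\ell_i$ are row vectors over $\Kb$, and fix $j$. Choose $z\neq0$ in $R$ such that $z\ell_i$ has entries in $R$ for all $i\leq j+c$. Then $[z]\ell$ has entries in $W(R)$ modulo $p^{j+c+1}$. By \eqref{iterate}, so does $p^c[z]\sigma^{mt}(\ell)$.

Thus every entry $y$ of $\ell_j$ satisfies $z\,y^{p^{mt}}\in R$ for all $m$. On a normal finite covering where $y$ and $z$ are defined, this forbids $y$ to have a pole along any divisor. Hence $y\in R$.
\end{proof}

\subsection{The section $s(M)$}\label{section s}

Let $\mu$ be the lowest slope of $M_\eta$, let $q$ be its multiplicity, and put $b:=q\mu\in\Z$. Let $M'_\eta\subset M_\eta$ be the saturated submodule on which the slopes exceed $\mu$, and let $M''_\eta$ be the quotient.

Since $\Kb$ is algebraically closed, $\det M''_\eta$ has a generator on which $\phi$ acts by $p^b$. We obtain a surjective linear form:
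$$\ell:\Lambda^qM_\eta\lra\det M''_\eta\simeq W(\Kb),\qquad\ell\circ\phi=p^b\,\sigma^*\ell.$$
The lowest slope of $\Lambda^qM_\eta$ is $b$, with multiplicity one. By Lemma \ref{lem extension}, the form $\ell$ extends to $\Lambda^qM$. Its reduction modulo $p$ is a non-zero section:
$$s(M)\in H^0\big(Y^+,\Lambda^q\Mb{}^\vee\big).$$

\begin{proposition}\label{prop zero}
Let $Y'$ be a finite covering of $Y$ to which $\Mb$, $\GK(M)$ and $s(M)$ descend. Let $\widetilde{Y}$ be the blow-up of the zero scheme of $s(M)$ in $Y'$, and $E$ its exceptional divisor. Then $\GK(M)-(p-1)E$ is nef on $\widetilde{Y}$.
\end{proposition}

\begin{proof}
On $\widetilde{Y}$, the section $s(M)$ defines a subbundle $\cO(E)$ of $\Lambda^q\Mb{}^\vee$. It satisfies the Pl\"ucker relations generically, hence everywhere. So $\Mb$ has on $\widetilde{Y}$ a quotient bundle of rank $q$ with determinant $\cO(-E)$. It remains to apply Theorem \ref{thm main} (1) on each curve mapping to $\widetilde{Y}$.
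\end{proof}

\begin{proposition}\label{prop nonzero}
Assume that $s(M)$ vanishes nowhere. Then $M'_\eta$ and $M''_\eta$ extend to an exact sequence of $F$-crystals over $Y^+$:
\begin{equation}\label{slope sequence}
0\lra M'\lra M\lra M''\lra0.
\end{equation}
Moreover there is an isogeny of $F$-crystals $\pi:M''\to N\otimes W(\cO_{Y^+})$, where $N$ is an $F$-crystal over $k$ with single slope $\mu$. The morphism $g:Y^+\to\mathrm{Gr}$ defined by $\pi$ satisfies:
\begin{equation}\label{isoclinic}
\GK(M'')=(p-1)\,g^*\Theta.
\end{equation}
\end{proposition}

\begin{proof}
The form $\ell$ is now surjective. It satisfies the Pl\"ucker relations, since $W(R)\subset W(\Kb)$. So it defines a quotient Witt bundle $M''$ of $M$ extending $M''_\eta$. The kernel $M'$ equals $M\cap M'_\eta$, and is therefore stable under $\phi$. The determinants of the maps induced by $\phi$ on $M'$ and $M''$ divide $\det\phi$, so these maps are isogenies.

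By the Dieudonn\'e--Manin classification, there are an $F$-crystal $N$ over $k$ and an isogeny $\pi:M''_\eta\to N\otimes W(\Kb)$. The space $N[1/p]$ has a basis on which $\phi_q$ acts by $p^b$. After multiplication by a power of $p$, Lemma \ref{lem extension} applies to the coordinates of $\pi$ in this basis. Together with \eqref{saturated}, this extends $\pi$ to $M''$.

Write locally $\det\pi=p^lw$, where the reduction $\bar w$ is non-zero. The maps $\phi$ on $M''$ and on $N$ both have length $b$. As $\pi$ commutes with them, $\bar w^p$ is a unit times $\bar w$. So $w$ is a unit, and $\pi$ is an isogeny.

Finally, apply \eqref{additivity} to the equality $\pi\circ\phi=\phi\circ\sigma^*\pi$. Since the Griffiths class of a constant crystal is zero, we get $\delta(\pi)+\GK(M'')=p\,\delta(\pi)$. This is \eqref{isoclinic}.
\end{proof}

\subsection{An alternative}

\begin{proposition}\label{prop alternative}
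At least one of the following holds.
\begin{enumerate}[(A)]
\item There are a finite covering $Y'$ of $Y$ and a closed subscheme $Z$, different from $\emptyset$ and from $Y'$, such that $\GK(M)-(p-1)E$ is nef on the blow-up of $Z$, where $E$ is the exceptional divisor.
\item $M$ is an iterated extension of $F$-crystals $M_i$ that admit isogenies to constant ones, and the associated morphisms $g_i:Y^+\to\mathrm{Gr}_i$ satisfy:
$$\GK(M)=(p-1)\sum_ig_i^*\Theta_i.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on the rank. If $s(M)$ has a zero, Proposition \ref{prop zero} gives (A). Otherwise we have the sequence \eqref{slope sequence}. If $M'$ is zero or satisfies (B), then $M$ satisfies (B).

Suppose that $M'$ satisfies (A). This property persists when $Y'$ is enlarged and $Z$ is pulled back, so we may assume that $g$ descends to $Y'$. Then $\GK(M)-\GK(M')$ is nef by \eqref{isoclinic}, and $M$ satisfies (A).
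\end{proof}

\section{Completing the proof of Theorem \ref{thm main}}\label{completion}

\subsection{Crystals of height zero}

We prove part (2). It is clear that (b) implies (c).

\subsubsection{(a) implies (b)}
Assume that $\hgt(M)=0$. Case (A) of Proposition \ref{prop alternative} is impossible, since on a curve $E$ has positive degree. So we are in case (B). The classes $\Theta_i$ being ample, every $g_i$ is constant, and so is every $M_i$.

Thus the Witt bundle $M$ is an iterated extension of trivial ones. By Lemma \ref{lem H1} it is trivial, and in a global basis the matrix of $\phi$ has entries in $W(k)$. Hence $M$ is constant.

\subsubsection{(c) implies (a)}
Assume (c). We argue by induction on the rank, with the notation of \ref{section s}, and we first show that $s:=s(M)$ has no zero.

Put $P:=\Lambda^qM$. Let $e$ generate the saturated submodule of slope $b$ of $P_\eta$, normalized so that $\phi(e)=p^be$ and $\ell(e)=p^c$ for some $c\geq0$. The slopes of $\ker\ell$ exceed $b$. Hence, for all large $m$, the map:
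$$\psi_m:=p^{c-mb}\phi_m:\sigma^{m*}P\lra P$$
is integral at the generic point, where it is congruent to $e\otimes\sigma^{m*}\ell$ modulo $p$. By \eqref{saturated} it is integral everywhere.

Its reduction $\bar\psi_m$ is non-zero. Whether it vanishes at a closed point $x$ depends only on the isomorphism class of $M_x$. By (c), it vanishes nowhere. Therefore, for every $x$ and all large $m$:
$$\ord_x\bar e+p^m\ord_xs=0.$$
This forces $\ord_xs=0$.

We may now use the sequence \eqref{slope sequence}. Let $\mu'>\mu$ be the lowest slope of $M'_\eta$, if $M'\neq0$. On $M'_\eta$, the map $\phi_m$ is divisible by $p^{\lfloor m\mu'\rfloor-c'}$ for a constant $c'$ and all large $m$. By \eqref{saturated} the same holds on every fiber $M'_x$, whose slopes are thus at least $\mu'$. On the other hand $M''_x$ has single slope $\mu$. So the fiber of \eqref{slope sequence} at $x$ is canonically attached to $M_x$, and both $M'$ and $M''$ satisfy (c). By induction $\hgt(M')=0$.

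It remains to see that $g$ is constant. Regard each $g(x)$ as a lattice between $p^lN$ and $N$, where $l=l(\pi)$, and fix a closed point $x_0$. By (c), we have $g(x)=\alpha\,g(x_0)$ for some automorphism $\alpha$ of the isocrystal $N[1/p]$. Then $p^l\alpha$ lies in $\End(N,\phi)$, and $g(x)=\alpha\,g(x_0)+p^lN$ depends only on the class of $p^l\alpha$ modulo $p^{2l}\End(N,\phi)$.

Now $\End(N,\phi)$ is a finitely generated $\Z_p$-module. So $g$ takes finitely many values, and is constant. By \eqref{isoclinic} we get $\hgt(M'')=0$, and finally $\hgt(M)=0$. \qed

\subsection{Ampleness}

We prove part (3). Put $L:=\GK(M)/(p-1)\in\Pic(S)\otimes\Q$. By noetherian induction, we may assume that $S=Y$ is a variety of dimension $d\geq1$, and that $L$ is ample on every closed subscheme different from $Y$. By the Nakai--Moishezon criterion, it suffices to show that $L^d>0$. We apply Proposition \ref{prop alternative} to the pullback of $M$ to $Y^+$.

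In case (B), the class $L$ is semiample on some finite covering of $Y$, by Theorem \ref{BS ample}. It is positive on all curves of that covering, so it is ample there, and $L^d>0$.

In case (A), the classes $L$ and $L-E$ are nef on the blow-up, hence so is $mL-E$ for every $m\geq1$. The class $L$ is ample on $Z$, which is finite over a closed subset of $Y$ different from $Y$. The restriction of $-E$ to $E$ is ample relative to $Z$. So $mL-E$ is ample on $E$ for $m$ large. Intersection numbers of nef classes with effective cycles are non-negative, and we conclude that:
$$(mL)^d\geq(mL)^d-(mL-E)^d=\sum_{i=0}^{d-1}E\cdot(mL)^i\cdot(mL-E)^{d-1-i}\geq E\cdot(mL-E)^{d-1}>0.$$
The proof of Theorem \ref{thm main} is complete. \qed

\section{Proof of Proposition \ref{prop Higgs}}\label{proof Higgs}

Passing to a perfect scheme forgets the Gauss--Manin connection, so Theorem \ref{thm main} (2) does not by itself control the Kodaira--Spencer class. We shall use purity to split the slope filtration, and then show that the crystal is constant over a formal disc.

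\subsection{Reduction to a finite field}

Spread $f$ out over a finitely generated $\F_p$-subalgebra of $k$, over which the Hodge sheaves are locally free. The crystalline Betti numbers of a smooth projective variety agree with its $\ell$-adic ones \cite{KM74}, so all the closed fibers are Mazur--Ogus families. The degree of $\GK^n(f)$ is preserved by specialization, and the non-vanishing of the cup product is an open condition. We may therefore assume that $k=\overline{\F}_p$, and that $f$ is defined over a finite field $k_0$.

\subsection{Splitting the slope filtration}

Let $\cE$ be the convergent $F$-isocrystal on $C_{k_0}$ given by the $n$-th relative crystalline cohomology of $f$ \cite{Ogus84}. It is overconvergent because $C$ is proper, and it is pure of weight $n$ by \cite{KM74}.

By Theorem \ref{thm main} (2), its Newton polygon is constant. So it has a filtration by sub-$F$-isocrystals whose graded pieces have single, pairwise distinct slopes \cite[Corollary 4.2]{Kedlaya22}.

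A pure overconvergent $F$-isocrystal on a smooth variety is semisimple once the Frobenius structure is forgotten \cite[Theorem 4.3.1]{AC18}. Each step $0\to\cE'\to\cE\to\cE''\to0$ of the filtration therefore has horizontal splittings. They form an affine space under the finite-dimensional space of horizontal maps $\cE''\to\cE'$. On the latter, the Frobenius of $k_0$ acts linearly without eigenvalue $1$, since $\cE'$ and $\cE''$ have no common slope. So there is a unique splitting fixed by this Frobenius, and by uniqueness it commutes with $\phi$.

Thus $\cE$ is a direct sum of $F$-isocrystals with a single slope.

\subsection{The crystal over a formal disc}

Let $k[[t]]$ be the completed local ring of $C$ at a closed point, and let $V$ be its integral closure in an algebraic closure of $k((t))$. Embed $W(k)[[t]]$ in $W(V)$ by $t\mapsto[t]$. As in \eqref{saturated}, we have:
\begin{equation}\label{saturated disc}
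W(k)[[t]][1/p]\cap W(V)=W(k)[[t]].
\end{equation}

Let $H$ be the $n$-th crystalline cohomology of $X_{k[[t]]}$ over $W(k)[[t]]$. The crystalline complex is represented by free modules of ranks $b_j$. Its differentials vanish, since they do over $W(V)$ by the proof of Proposition \ref{prop comparison}. So $H$ is free, $H/p$ is the de Rham cohomology, and $H\otimes W(V)$ is the pullback of $\sigma^*M$.

An $F$-crystal over $k[[t]]$ with the same single slope at both points is isogenous to a constant one \cite[Theorem 2.7.1]{Katz79}. By the splitting above, there is an isomorphism compatible with Frobenius and connections:
$$H[1/p]\simeq N\otimes W(k)[[t]],$$
where $N$ is an $F$-isocrystal over $k$.

On the other hand, $\Spec V\to C$ factors through $C^+$. By Theorem \ref{thm main} (2), we have $H\otimes W(V)\simeq H_0\otimes W(V)$ for some $F$-crystal $H_0$ over $k$. Morphisms of $F$-isocrystals do not change under an extension of algebraically closed fields, so the resulting identification of $H_0[1/p]$ with $N$ is defined over $k$.

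We now have two lattices, $H$ and $H_0\otimes W(k)[[t]]$, in $N\otimes W(k)[[t]]$, and they agree over $W(V)$. By \eqref{saturated disc} they are equal. Hence $H$ has a horizontal basis, and the Gauss--Manin connection on $\cH^n$ has zero $p$-curvature.

For a smooth proper family with locally free Hodge sheaves and degenerate Hodge--de Rham spectral sequence, Katz has computed the map induced by the $p$-curvature on the graded pieces of the conjugate filtration. Up to sign, it is the Frobenius pullback of cup product with the Kodaira--Spencer class \cite[Theorem 3.2]{Katz72}. That cup product is therefore zero, which proves Proposition \ref{prop Higgs}. \qed

\begin{thebibliography}{MW04}

\bibitem[AC18]{AC18}
T.~Abe and D.~Caro. Theory of weights in $p$-adic cohomology. \emph{Amer. J. Math.}, 140:879--975, 2018.

\bibitem[BBT23]{BBT23}
B.~Bakker, Y.~Brunebarbe, and J.~Tsimerman. o-minimal GAGA and a conjecture of Griffiths. \emph{Invent. Math.}, 232:163--228, 2023.

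\bibitem[BO78]{BO78}
P.~Berthelot and A.~Ogus. \emph{Notes on crystalline cohomology}. Princeton University Press, 1978.

\bibitem[BS17]{BS17}
B.~Bhatt and P.~Scholze. Projectivity of the Witt vector affine Grassmannian. \emph{Invent. Math.}, 209:329--423, 2017.

\bibitem[Gol19]{Goldring19}
W.~Goldring. The Griffiths bundle is generated by groups. \emph{Math. Ann.}, 375:1283--1305, 2019. arXiv:1811.12916.

\bibitem[GK19]{GK19}
W.~Goldring and J.-S. Koskivirta. Strata Hasse invariants, Hecke algebras and Galois representations. \emph{Invent. Math.}, 217:887--984, 2019.

\bibitem[Gri70]{Griffiths70}
P.~Griffiths. Periods of integrals on algebraic manifolds, III. \emph{Publ. Math. IH\'ES}, 38:125--180, 1970.

\bibitem[GLP25]{GLP25}
R.~Griffon, S.~Le Fourn, and F.~Pazuki. Variation of height in an isogeny class over a function field. arXiv:2503.14318, 2025.

\bibitem[Kat89]{Kato89}
K.~Kato. Logarithmic structures of Fontaine--Illusie. In \emph{Algebraic analysis, geometry, and number theory}, pages 191--224. Johns Hopkins University Press, 1989.

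\bibitem[Kat18]{Kato18}
K.~Kato. Height functions for motives. \emph{Selecta Math. (N.S.)}, 24:403--472, 2018.

\bibitem[Ktz72]{Katz72}
N.~Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). \emph{Invent. Math.}, 18:1--118, 1972.

\bibitem[Ktz79]{Katz79}
N.~Katz. Slope filtration of $F$-crystals. \emph{Ast\'erisque}, 63:113--163, 1979.

\bibitem[KM74]{KM74}
N.~Katz and W.~Messing. Some consequences of the Riemann hypothesis for varieties over finite fields. \emph{Invent. Math.}, 23:73--77, 1974.

\bibitem[Ked22]{Kedlaya22}
K.~Kedlaya. Notes on isocrystals. \emph{J. Number Theory}, 237:353--394, 2022.

\bibitem[KY23]{KY23}
T.~Koshikawa and Z.~Yao. Logarithmic prismatic cohomology II. arXiv:2306.00364, 2023.

\bibitem[Lgr15]{Langer15}
A.~Langer. Bogomolov's inequality for Higgs sheaves in positive characteristic. \emph{Invent. Math.}, 199:889--920, 2015.

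\bibitem[Lgt75]{Langton75}
S.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.}, 101:88--110, 1975.

\bibitem[MP15]{Madapusi15}
K.~Madapusi Pera. The Tate conjecture for K3 surfaces in odd characteristic. \emph{Invent. Math.}, 201:625--668, 2015.

\bibitem[Mau14]{Maulik14}
D.~Maulik. Supersingular K3 surfaces for large primes. \emph{Duke Math. J.}, 163:2357--2425, 2014.

\bibitem[MW04]{MW04}
B.~Moonen and T.~Wedhorn. Discrete invariants of varieties in positive characteristic. \emph{Int. Math. Res. Not.}, 72:3855--3903, 2004.

\bibitem[Mor24]{Mordant24}
T.~Mordant. Griffiths heights and pencils of hypersurfaces. arXiv:2212.11019v3, 2024.

\bibitem[MB81]{MB81}
L.~Moret-Bailly. Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$. \emph{Ast\'erisque}, 86:109--140, 1981.

\bibitem[MB85]{MB85}
L.~Moret-Bailly. Pinceaux de vari\'et\'es ab\'eliennes. \emph{Ast\'erisque}, 129, 1985.

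\bibitem[Ogu84]{Ogus84}
A.~Ogus. $F$-isocrystals and de Rham cohomology II: convergent isocrystals. \emph{Duke Math. J.}, 51:765--850, 1984.

\bibitem[OV07]{OV07}
A.~Ogus and V.~Vologodsky. Nonabelian Hodge theory in characteristic $p$. \emph{Publ. Math. IH\'ES}, 106:1--138, 2007.

\bibitem[Pet84]{Peters84}
C.~Peters. A criterion for flatness of Hodge bundles over curves and geometric applications. \emph{Math. Ann.}, 268:1--19, 1984.

\bibitem[Yua21]{Yuan21}
X.~Yuan. Positivity of Hodge bundles of abelian varieties over function fields. \emph{Compos. Math.}, 157:1964--2000, 2021.

\end{thebibliography}

\end{document}
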